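\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\LL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\sc Shrinking Ricci solitons with unbounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a complete gradient shrinking K\"ahler--Ricci soliton, of complex dimension $20$, whose curvature is unbounded. It generates a self-similar Ricci flow with unbounded curvature at every time.
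\end{abstract}

\section{Introduction}

A gradient shrinking Ricci soliton, or \emph{shrinker}, is a Riemannian manifold $(M,g)$ carrying a function $f$ with
\begin{equation}\label{eq:shrinker}
\Ric+\nabla^2f=g .
\end{equation}
A complete shrinker generates a Ricci flow $g(\tau)=-2\tau\,\Phi_\tau^*g$, $\tau<0$, where the diffeomorphisms $\Phi_\tau$ are obtained by integrating $\nabla f$. These flows are the basic models for singularities.

The classical theory of noncompact Ricci flow assumes bounded curvature. Giesen and Topping \cite{GT13} showed that this is a real restriction: every noncompact Riemann surface carries a complete flow whose curvature is unbounded at all times. Cabezas-Rivas and Wilking \cite{CW15} found such flows with nonnegative curvature in higher dimensions. Parts of the theory have since been freed from the assumption, most recently pseudolocality \cite{HP26}.

The flows just mentioned are built by inserting smaller and smaller cigars into the initial metric. A shrinker solves an elliptic equation and leaves no such freedom. Shrinkers also arise as blow-up limits with no curvature bound attached \cite{Bam20}, while many theorems about them assume one. This has led to a well-known question:
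\begin{quote}
\emph{Does every complete shrinker have bounded curvature?}
\end{quote}

In dimensions two and three the answer is yes, by classification (see \cite{CCZ08}). In dimension four one has the following.

\begin{thm}{\rm(Munteanu--J.~Wang \cite{MW15}, Li--B.~Wang \cite{LW23}.)}
A complete shrinker of real dimension four has bounded curvature if its scalar curvature is bounded, or if it is K\"ahler.
\end{thm}

In any dimension, a bound on the Ricci curvature forces the full curvature tensor to grow at most polynomially \cite{MW11}. All earlier examples that we know of, such as those of \cite{FIK03,BCCD24}, have bounded curvature. We show that the answer is nevertheless no, even for K\"ahler metrics.

\begin{thm}{\rm\bf(Main theorem.)}\label{thm:main}
There is a complete K\"ahler shrinker $(X,g,f)$ of complex dimension $20$ with $\sup_X|\Rm|=\infty$. The Ricci flow that it generates is complete and has unbounded curvature for every $\tau\in(-\infty,0)$.
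\end{thm}

\begin{rmk}
Products with the Gaussian shrinker give examples in every real dimension $n\ge40$, which are K\"ahler when $n$ is even. We have not tried to minimise the dimension. We do not decide whether the scalar curvature of $X$ is bounded, or whether $X$ is a blow-up limit of a compact flow.
\end{rmk}

The idea is to make the shrinker contain a Type~II singularity at spatial infinity. Sun and Zhang \cite{SZ24} proved that every complete K\"ahler shrinker is a Fano fibration. Our $X$ fibres over $\C^{14}$, and its general fibre $F$ is a Fano manifold that fails the barycentre condition for the existence of a soliton. We twist the fibration so that $X$ satisfies its own barycentre condition, and from this we construct the shrinker. The twisting fades at infinity, where the metrics on the fibres approximately follow the K\"ahler--Ricci flow on $F$. Their Ding functional therefore tends to $-\infty$. Bounded curvature would keep it bounded below.

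Several ingredients have precedents. Type~II K\"ahler--Ricci flows on Fano manifolds were found by Li, Tian and Zhu \cite{LTZ24}, and unstable blow-ups of quadrics by Delcroix \cite{Del22}. The bundle ansatz goes back to Koiso, and its reading as a weight on the fibre is developed in \cite{AJL23}. The ansatz on the quadric is Stenzel's \cite{Ste93}. Our zeroth-order estimate adapts the convex analysis of \cite{WZ04,BB13}, and Lemma~\ref{lem:E} is in the spirit of \cite{Kla14}. The one deep existence result that we use is Delcroix's theorem for \emph{compact} spherical manifolds \cite{Del20}.

The paper is arranged as follows. In \S\ref{sec:red} we describe $X$ and reduce \eqref{eq:shrinker} to a real Monge--Amp\`ere equation in three variables. In \S\ref{sec:bar} we estimate the barycentres of $F$ and $X$. In \S\ref{sec:ex} we obtain the shrinker as a limit of solutions coming from compact solitons of growing dimension. Section~\ref{sec:unb} shows that its curvature is unbounded. The results that we quote are stated in the appendix.

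\section{Shrinkers on a bundle of blown-up quadrics}

For a K\"ahler form $\omega=ig_{j\bar k}\,dz^j\wedge d\bar z^k$ we put $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, and we use the corresponding Hermitian norms and $(1,0)$-gradients. If $\Omega$ is a local holomorphic volume form, the Ricci form of $e^{-U}|\Omega|^2$ is $\ddb U$. So $\omega=\ddb U$ is a shrinker if
\begin{equation}\label{eq:cma}
\omega^n=c\,e^{f-U}|\Omega|^2
\end{equation}
for a real function $f$ with holomorphic gradient. We write $a_-=\max\{-a,0\}$.

\subsection{Reduction to a real equation}\label{sec:red}

Let $Q\subset\PP^6$ be the quadric $z_1^2+\dots+z_6^2=z_0^2$. Let $Q^\circ$ be its affine part $z_0=1$, with $\SO(6,\C)$-invariant volume form $\Omega_Q$, and let $Q_\infty=Q\setminus Q^\circ$. Define
\[
F=\text{the blow-up of $Q\times\PP^1$ along $Q_\infty\times\{0\}$},\qquad Y=F\times\C .
\]
Let $\zeta$ be the affine coordinate on $\PP^1$ and $w$ the coordinate on $\C$. The group $\SO(6)\times T^2$ acts on $Y$, with $T^2$ rotating $\zeta$ and $w$. On the dense set $Q^\circ\times\C^*\times\C^*$ put
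\[
\cosh x=|z_1|^2+\dots+|z_6|^2,\quad s=\log|\zeta|^2,\quad t=\log|w|^2,\quad
\Omega=\Omega_Q\wedge\frac{d\zeta}{\zeta}\wedge\frac{dw}{w}.
\]
Invariant functions are functions of $(x,s,t)$ that are even in $x$.

Let $H_1,H_2$ be the hyperplane classes of $Q$ and $\PP^1$, and $H_3$ the exceptional divisor. Then $-K_F=4H_1+H_2+(H_1+H_2-H_3)$. The last system is generated by $1,\zeta,z_j\zeta$, and the three systems together embed $F$. Adding their Fubini--Study potentials gives
\[
u_F=4\log(1+\cosh x)+\log(1+e^s)+\log\bigl(1+e^s(1+\cosh x)\bigr)-s .
\]
Thus $e^{-u_F}|\Omega_Q\wedge d\zeta/\zeta|^2$ is a smooth volume form on $F$ whose Ricci form is K\"ahler. Moreover $u_F=h+O(1)$, where $h(x,s)$ is the support function of the polygon
\[
P_F=\{(p,a): |a|\le1,\ |p|\le5-a_-\}.
\]
A superscript $+$ on a polyhedron will denote its part with $p\ge0$.

\begin{defn}
An invariant function $u(x,s,t)$ is \emph{admissible} if $u-u_F+t$ extends smoothly to $Y$ and $\omega_u=\ddb u$ extends to a K\"ahler form on $Y$. We then write
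\[
(p,a,y)=(u_x,u_s,u_t).
\]
\end{defn}

For admissible $u$, the form $e^{-u}|\Omega|^2$ is a smooth volume form on $Y$. The functions $a$ and $y$ are smooth on $Y$, with gradients $\xi_1=\zeta\partial_\zeta$ and $\xi_2=w\partial_w$. We have $y\ge-1$, with equality exactly where $w=0$.

The \emph{slice} is the set where $z=(\cos\theta,\sin\theta,0,0,0,0)$ with $\theta\in\C$, and $\zeta,w\in\C^*$. On it we let $x=2\,\mathrm{Im}\,\theta$ take both signs, and we put $\xi_0=i\partial_\theta$. The closure of the slice meets every $\SO(6)$-orbit, and is the product of $\C$ with a toric surface. On each copy of that surface $(p,a)$ is a moment map with image $P_F$. In particular it sends the toric boundary to $\partial P_F$.

At a point of the slice, the Hermitian products of $\xi_0,\xi_1,\xi_2$ form the matrix $D^2u$. In the transverse coordinates $\epsilon\in\C^4$ given by $z=(\sqrt{1-\epsilon\cdot\epsilon}\,(\cos\theta,\sin\theta),\epsilon)$, we have $\partial_\epsilon|z|^2=0$ and $\partial_\epsilon\bar\partial_\epsilon|z|^2=\mathrm{Id}$ at $\epsilon=0$. So the four vectors $\partial_{\epsilon_j}$ are orthogonal to the slice and to each other, with squared length $p/\sinh x$. Hence
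\begin{equation}\label{eq:det}
\omega_u^7=\mathrm{const}\cdot(p/\sinh x)^4\det D^2u\;|\Omega|^2 .
\end{equation}

Now let $X\to\PP^{13}$ be the bundle with fibre $Y$ in which $\zeta$ and $w$ are fibre coordinates of $\mathcal O(-12)$ and $\mathcal O(-1)$. It has complex dimension $20$, and $\SU(14)$ acts on it. Over the chart $b\in\C^{13}$ put $\sigma=\log(1+|b|^2)$, and extend $s$, $t$ and an admissible $u$ by
\[
s=\log|\zeta|^2+12\sigma,\qquad t=\log|w|^2+\sigma,\qquad U=u(x,s,t)+14\sigma .
\]
Then $e^{-U}|\Omega\wedge db|^2$ is a smooth $\SU(14)$-invariant volume form on $X$. At $b=0$, where $d\sigma=0$, its Ricci form is
\begin{equation}\label{eq:bundle}
\omega=\omega_u+G\,\ddb\sigma,\qquad G=14+12a+y\ \ge\ 2+y\ \ge\ 1 .
\end{equation}
By homogeneity $\omega$ is K\"ahler on $X$, and the gradients of $a$ and $y$ are again $\xi_1$ and $\xi_2$. By \eqref{eq:cma}, \eqref{eq:det} and \eqref{eq:bundle}, it is a shrinker with $f=\alpha a+\beta y$ provided that, for some constant $c>0$,
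\begin{equation}\label{eq:rma}
p^4G^{13}e^{-\alpha a-\beta y}\det D^2u=c\,e^{-u}\sinh^4x .
\end{equation}

\subsection{Two barycentres}\label{sec:bar}

Equation \eqref{eq:rma} says that $\nabla u$ transports $e^{-u}\sinh^4x$ on $\{x>0\}$ to a multiple of $p^4G^{13}e^{-\alpha a-\beta y}$. Integration by parts then forces the mean values
\[
\av a=\av y=0,\qquad \av p=4\av{\coth x}>4 .
\]
The next lemma says that $X$ meets this requirement and that $F$ violates its analogue. Put $P=P_F\times[-1,\infty)$.

\begin{lemma}\label{lem:bar}
\begin{enumerate}
\item[(i)] There is $\alpha_F$ such that the probability measure $\pi_F\propto p^4e^{-\alpha_Fa}\,dp\,da$ on $P_F^+$ has $\av a=0$ and $\av p<4$.
\item[(ii)] There are $\alpha\in\R$ and $\beta>1$ such that the probability measure $\pi\propto p^4G^{13}e^{-\alpha a-\beta y}\,dp\,da\,dy$ on $P^+$ has $\av a=\av y=0$ and $\av p>4$.
\end{enumerate}
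\end{lemma}

\begin{proof}
In each case the mass of the unnormalised measure is a strictly convex proper function of $\alpha_F\in\R$, respectively of $(\alpha,\beta)\in\R\times(0,\infty)$. At its minimum the means of $a$, and of $y$ in case (ii), vanish. Given the other variables, $p$ has density proportional to $p^4$ on $[0,5-a_-]$. Hence
\[
\av p=\tfrac56\bigl(5-\av{a_-}\bigr)=\tfrac56\bigl(5-\tfrac12\av{|a|}\bigr).
\]
So we must show that $\av{|a|}>\frac25$ in (i) and $\av{|a|}<\frac25$ in (ii).

(i) The density of $a$ is proportional to $\varrho$, where for $r\in[0,1]$
\[
\varrho(r)=e^{-\alpha_Fr},\qquad \varrho(-r)=e^{\alpha_Fr}(1-r/5)^5 .
\]
The logarithmic derivative of $(1-r/5)^5$ lies in $[-\frac54,-1]$. Since $\av a=0$, comparing $\varrho(r)$ with $\varrho(-r)$ gives $\frac12\le\alpha_F\le\frac58$. Thus $e^{3r/4}(\varrho(r)+\varrho(-r))$ is nondecreasing, and $\av{|a|}$ is at least the mean of the density $e^{-3r/4}$ on $[0,1]$. As $e^{3/4}>2.1$,
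\[
\av{|a|}\ge\frac43-\frac1{e^{3/4}-1}>\frac43-\frac{10}{11}>\frac25 .
\]

(ii) By Theorem~\ref{thm:logconc}(i), the variable $G>0$ has density $r^{13}\vartheta(r)$ with $\vartheta$ log-concave, and $1+y\ge0$ has a log-concave density. Their means are $14$ and $1$. By Theorem~\ref{thm:logconc}(ii) their variances are at most $14$ and $1$. Since $12a=(G-14)-y$,
\[
\av{|a|}\le\av{a^2}^{1/2}\le\frac{\sqrt{14}+1}{12}<\frac25 .
\]
Finally, integrating the $y$-derivative of $(1+y)$ times the density of $\pi$ gives $\beta=1+13\av{(1+y)/G}>1$.
\end{proof}

\subsection{Existence of the shrinker}\label{sec:ex}

We first replace the factor $\C$ of $Y$ by a large projective space. Put
\[
P_N=P_F\times[-1,N],\qquad v_N=G^{13}(1-y/N)^{N-1}e^{-\alpha_Na-\beta_Ny}.
\]
Let $\pi_N\propto p^4v_N$ be the probability measure on $P_N^+$, with $\alpha_N,\beta_N$ chosen so that $\av a=\av y=0$. The factor $(1-y/N)^{N-1}$ is at most $e^{-y(N-1)/N}$ and tends to $e^{-y}$. So the convex functions minimised by $(\alpha_N,\beta_N+1)$ converge to the one minimised by $(\alpha,\beta)$. It follows that $\alpha_N\to\alpha$ and $\beta_N\to\beta-1>0$, and that $\pi_N\to\pi$ with uniformly exponential tails.

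In this subsection $N$ is large, and the constants $c,C>0$ are independent of $N$. In particular
\begin{equation}\label{eq:stable}
\beta_N>0,\qquad \int p\,d\pi_N\ge4+c .
\end{equation}

\begin{lemma}\label{lem:compact}
There is an admissible $u=u_N$ such that $u-u_F-(N+1)\log(1+e^t)+t$ extends smoothly to $\bar Y=F\times\PP^1$, the form $\omega_u$ is K\"ahler on $\bar Y$, and on $Y$
\begin{equation}\label{eq:N}
v_N\,\omega_u^7=c_N\,e^{-u}|\Omega|^2
\end{equation}
for a constant $c_N>0$.
\end{lemma}

\begin{proof}
Define $X_N$ like $X$, but with the line bundle $\mathcal O(-1)$ replaced by the $\PP^N$-bundle of lines in $\mathcal O(-1)\oplus\mathcal O^N$. Use coordinates $[w:1:b']$ on $\PP^N$, with $b'\in\C^{N-1}$, and put
\[
\sigma'=\log(1+|b'|^2),\qquad t=\log|w|^2+\sigma-\sigma',\qquad U=u+14\sigma+N\sigma' .
\]
At $b=b'=0$ we have
\begin{equation}\label{eq:bundleN}
\ddb U=\omega_u+G\,\ddb\sigma+(N-y)\,\ddb\sigma' .
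\end{equation}
The choice $u=u_F+(N+1)\log(1+e^t)-t$ gives a smooth volume form $e^{-U}|\Omega\wedge db\wedge db'|^2$ on $X_N$. Its Ricci form is positive on the fibres $F\times\PP^N$, and hence everywhere because $G>0$. So $X_N$ is Fano.

It is spherical for $\SO(6,\C)\times\mathrm{SL}(14)\times\mathrm{SL}(N)\times(\C^*)^2$. Its open orbit is the product of the symmetric space $Q^\circ$ with a $(\C^*)^2$-bundle over $\PP^{13}\times\PP^{N-1}$. The irreducible summands of $H^0(X_N,-rK_{X_N})$ are spanned by products of $\zeta^{ra}w^{ry}$, harmonic polynomials of degree $rp$ in $z$, and forms of degrees $rG$ and $r(N-y)$ on the two projective spaces. In the coordinates $(p,a,y)$ the data of Theorem~\ref{thm:delcroix} are therefore as follows.
\begin{itemize}
\item The moment polytope is $P_N^+$.
\item The product of the roots is a multiple of $p^4G^{13}(N-y)^{N-1}$.
\item The sum of the roots is $(4,0,0)$.
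\item The only spherical root points along the positive $p$-axis.
\end{itemize}
By \eqref{eq:stable}, that theorem gives a soliton with $f=\alpha_Na+\beta_Ny$ that is invariant under $\SO(6)\times\SU(14)\times\SU(N)\times T^2$. Its potential differs from the one above by a smooth invariant function, so it again has the form $U$. Restricting \eqref{eq:cma} to $b=b'=0$ and using \eqref{eq:bundleN} gives \eqref{eq:N}.
\end{proof}

Write $(\mu_1,\mu_2)=(a,y)$, and let $\lambda_j$ and $\lambda_{jl}$ be the first and second derivatives of $\log v_N$ in these variables. On $T^2$-invariant functions on $Y$ we use the real elliptic operator
\[
\LL=\Delta+\lambda_1\xi_1+\lambda_2\xi_2 .
\]
The following estimate will eventually give completeness.

\begin{lemma}\label{lem:E}
The function $E=|\xi_2|^2=u_{tt}$ satisfies
\[
E\le\Theta(y):=\frac{(1+y)(N-y)}{N+1}.
\]
\end{lemma}

\begin{proof}
The Lie derivative of $\omega_u$ along $\xi_j$ is $\ddb\mu_j$, and $\xi_j\mu_l=\xi_l\mu_j$. Differentiating \eqref{eq:N} once and twice along $\xi_2$ gives $\LL y=-y$ and
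\[
\LL E=|\partial\bar\partial y|^2-\sum_{j,l}\lambda_{jl}(\xi_2\mu_j)(\xi_2\mu_l)-E
\ \ge\ \frac{(\xi_2E)^2}{E^2}+\frac{(N-1)E^2}{(N-y)^2}-E .
\]
Here we used $\partial\bar\partial y(\xi_2,\bar\xi_2)=\xi_2E$ and the concavity of $\log G$.

Since $\omega_u$ is smooth and K\"ahler on $\bar Y$, the ratio $E/\Theta$ extends continuously to $w=0$ and $w=\infty$ with value $1$. Suppose that its maximum is $\kappa>1$. At a maximum point,
\[
E=\kappa\Theta,\qquad \xi_2E=\kappa\Theta'E,\qquad \LL E\le\kappa(\Theta''E-y\Theta').
\]
Combining these with the previous inequality gives
\[
\kappa\Bigl(\Theta'^2-\Theta\Theta''+\frac{(N-1)\Theta^2}{(N-y)^2}\Bigr)\le\Theta-y\Theta' .
\]
The bracket and the right-hand side both equal $(N+y^2)/(N+1)$. So $\kappa\le1$, a contradiction.
\end{proof}

Write $\mathbf x=(x,s,t)$. The map $\nabla u$ is a diffeomorphism from $\R^3$ onto the interior of $P_N$. The Legendre transform $\varphi$ of $u$ is continuous on $P_N$ and even in $p$. By \eqref{eq:det} and \eqref{eq:N}, $\nabla u$ transports the probability measure
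\[
\nu=Z^{-1}e^{-u}\sinh^4x\,d\mathbf x\quad\text{on }\{x>0\}
\]
to $\pi_N$. We may add a constant to $u$ and translate it in $s$ and $t$. So, with $\mathbf q_*=(4,0,0)$, we can assume that
\[
\varphi(\mathbf q_*)=0,\qquad \nabla\varphi(\mathbf q_*)=\mathbf x_*=(x_*,0,0),\quad x_*>0 .
\]

\begin{lemma}\label{lem:C0}
We have $c\le c_N\le C$. For every $R\ge1$ there is a constant $C_R$ such that for $N\ge2R$
\begin{equation}\label{eq:C0}
\max\{-t,Rt\}-C_R\ \le\ u(x,s,t)-h(x,s)\ \le\ e^t-t+C .
\end{equation}
\end{lemma}

\begin{proof}
For a continuous convex function $\phi$ on $P_N$, with Legendre transform $\phi^*$, put
\[
\mathcal D(\phi)=\int\phi\,d\pi_N-\log\int_{x>0}e^{-\phi^*}\sinh^4x\,d\mathbf x .
\]
Along $\phi_r=(1-r)\varphi+ry^2$, the function $\phi_r^*(\mathbf x)$ is jointly convex in $(\mathbf x,r)$. Since $\sinh x$ is log-concave, $\mathcal D(\phi_r)$ is convex by Theorem~\ref{thm:logconc}(i). Its derivative at $r=0$ is
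\[
\int(y^2-\varphi)\,d\pi_N-\int(y^2-\varphi)\circ\nabla u\,d\nu=0 .
\]
As $(y^2)^*\le h+t^2/4$, we conclude that $\mathcal D(\varphi)\le\mathcal D(y^2)\le C$.

Put $\tilde\varphi=\varphi-x_*(p-4)\ge0$ and $I=\int\tilde\varphi\,d\pi_N$. The density of $\pi_N$ is bounded below on a fixed ball about $\mathbf q_*$. By convexity, $\tilde\varphi(\mathbf q_*+\mathbf q)\le CI|\mathbf q|$ for $|\mathbf q|\le c$. Testing the Legendre transform with $|\mathbf q|=c/(1+I)$ gives
\begin{equation}\label{eq:growth}
u(\mathbf x)\ge4x+\frac{c\,|\mathbf x-\mathbf x_*|}{1+I}-C .
\end{equation}
Hence $Z\le C(1+I)^3$, and by \eqref{eq:stable}
\[
C\ge\mathcal D(\varphi)\ge I+cx_*-3\log(1+I)-C .
\]
So $I$, $x_*$ and $Z$ are bounded above.

At $\mathbf x_*$ we have $u=4x_*$ and $y=0$. On the line $(x_*,0,t)$ we have $y\ge-1$ and, by Lemma~\ref{lem:E}, $y_t\le1+y$. Thus $u(x_*,0,t)\le e^t-t+C$. Since $(u_x,u_s)\in P_F$, the upper bound in \eqref{eq:C0} follows. It implies $Z\ge c$. The constant $c_N$ is a fixed multiple of $Z^{-1}\int_{P_N^+}p^4v_N$, so $c\le c_N\le C$.

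By \eqref{eq:growth}, the density of $\nu$ is now at most $Ce^{-c|\mathbf x|}$. Therefore
\[
\int|\nabla\varphi|^4d\pi_N=\int|\mathbf x|^4d\nu\le C .
\]
On the convex set $P\cap\{p\ge1,\ y\le R\}$ the density of $\pi_N$ has a positive lower bound depending only on $R$. Morrey's inequality gives $\varphi\le C_R$ there. By evenness and convexity in $p$, the same bound holds on all of $P\cap\{y\le R\}$. Taking Legendre transforms gives the lower bound in \eqref{eq:C0}.
\end{proof}

Let $\hat u=u_F+2\log(1+e^t)-t$. Then $\hat\omega=\ddb\hat u$ is a fixed K\"ahler form on $\bar Y$, and its moment maps $\hat\mu_j=\xi_j\hat u$ take values in $[-1,1]$. The function $\chi=u-\hat u$ is smooth on $Y$ and tends to $+\infty$ as $w\to\infty$. By \eqref{eq:C0},
\begin{equation}\label{eq:chi}
-C\le\chi\le C+|w|^2 .
\end{equation}

\begin{lemma}\label{lem:C2}
There is a constant $A$, independent of $N$, such that $S:=\tr_{\omega_u}\hat\omega\le Ce^{A\chi}$ on $Y$.
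\end{lemma}

\begin{proof}
By \eqref{eq:N},
\[
\Ric(\omega_u)=\omega_u+\sum_j\lambda_j\,\ddb\mu_j+\sum_{j,l}\lambda_{jl}\,i\partial\mu_j\wedge\bar\partial\mu_l .
\]
Also $\xi_jS=\tr_{\omega_u}\ddb\hat\mu_j-\langle\ddb\mu_j,\hat\omega\rangle_{\omega_u}$. When we insert these in Theorem~\ref{thm:reg}(i), the terms containing $\ddb\mu_j$ cancel. Writing $\hat g$ for the Hermitian metric of $\hat\omega$, we are left with
\[
\LL\log S\ge-CS-C\bigl(|\lambda_1|+|\lambda_2|\bigr)+\frac1S\sum_{j,l}\lambda_{jl}\,\hat g(\xi_j,\bar\xi_l).
\]
Put $\Lambda=(N-1)/(N-y)\ge\frac12$. Then $\lambda_1$ is bounded and $\lambda_2=13/G-\Lambda-\beta_N$. The $\lambda_{jl}$ are bounded, apart from a term $-(N-1)/(N-y)^2$ in $\lambda_{22}$. Since $\hat g(\xi_2,\bar\xi_2)\le SE$, Lemma~\ref{lem:E} shows that this term contributes at least $-(1+y)/(N-y)\ge-2\Lambda$. So wherever $S\ge1$,
\[
\LL\log S\ge-C_1S-C\Lambda .
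\]
On the other hand,
\[
\LL\chi=7-S+\sum_j\lambda_j(\mu_j-\hat\mu_j)\le C-S+\lambda_2(y-\hat\mu_2).
\]
With $A=C_1+1$ we obtain, wherever $S\ge1$,
\[
\LL(\log S-A\chi)\ge S-C\Lambda-A\lambda_2(y-\hat\mu_2).
\]
For $y\ge52$ we have $\lambda_2\le-\Lambda/2$. So the last two terms have a nonnegative sum once $y$ exceeds some fixed $y_0$. For $y\le y_0$ they are bounded. Hence $\LL(\log S-A\chi)\ge S-C$ wherever $S\ge1$.

For each $N$ the function $S$ is bounded on $\bar Y$, so $\log S-A\chi$ attains its maximum on $Y$. At that point $S\le C$. The lemma now follows from the lower bound in \eqref{eq:chi}.
\end{proof}

\begin{prop}\label{prop:exist}
There is an admissible solution $u$ of \eqref{eq:rma} that satisfies \eqref{eq:C0} for every $R\ge1$. The function $y$ is proper on $X$, and the resulting shrinker on $X$ is complete.
\end{prop}

\begin{proof}
By \eqref{eq:C0} and convexity in $t$, the functions $y=\partial_tu_N$ are uniformly bounded on compact subsets of $Y$. On such sets $v_N$ and $\chi$ are bounded, and $v_N$ is bounded away from zero. Lemma~\ref{lem:C2} and \eqref{eq:N} then show that $\omega_{u_N}$ is locally uniformly equivalent to $\hat\omega$.

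In particular $\chi$ is locally bounded in $C^{1,1/2}$. Since $\mu_j=\hat\mu_j+\xi_j\chi$, the density of $\omega_{u_N}^7$ is locally bounded in $C^{1/2}$. Theorem~\ref{thm:reg}(ii) and Schauder estimates give local bounds on all derivatives. A subsequence therefore converges smoothly on compact subsets of $Y$ to an admissible solution of \eqref{eq:rma}. It satisfies \eqref{eq:C0} and $u_{tt}\le1+y$.

For $t>0$, convexity and \eqref{eq:C0} give
\[
y\ge\frac{u(x,s,t)-u(x,s,0)}t\ge R-\frac{C_R+C}t
\]
for every $R$. So $y$ is proper on $Y$, and hence on $X$. Since $|\nabla y|^2=u_{tt}\le1+y$, the proper function $\sqrt{2+y}$ is Lipschitz. Thus the metric is complete.
\end{proof}

\section{A shrinker with unbounded curvature}\label{sec:unb}

We now show that the shrinker of Proposition~\ref{prop:exist} proves Theorem~\ref{thm:main}. The first step is to translate a curvature bound into bounds on $u$. The key fact is that, under such a bound, a small orbit of a group of isometries must lie near a fixed point.

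\begin{lemma}\label{lem:bdd}
Suppose that the shrinker of Proposition~\ref{prop:exist} has bounded curvature. Then:
\begin{enumerate}
\item[(a)] $u_{xt}$ and $u_{st}$ are bounded, and $\beta u_{tt}/y\to1$ uniformly as $y\to\infty$;
\item[(b)] there is $c_0\in(0,1)$ such that $p\ge c_0$ whenever $x\ge1$;
\item[(c)] for every compact subset $K$ of the interior of $P_F^+$, the Hessian of $u$ in the variables $(x,s)$ has a uniform positive lower bound on the set where $(p,a)\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each element of $\mathfrak{so}(6)\oplus\mathfrak u(1)$, where $\mathfrak u(1)$ rotates $\zeta$, gives a Killing field on $X$. It also gives a holomorphic field $\xi$, which is the gradient of the real moment function $\mu=\xi U$. Let $\mu_0$ be the moment function for the rotation of the $(z_1,z_2)$-plane. On the slice this rotation has $\xi=\xi_0$ and $\mu_0=p$. The slice is fixed by $\SO(4)$, so the other standard components of the $\mathfrak{so}(6)$ moment map vanish there. Thus that moment map has norm $|p|\le5$, and every $\mu$ is bounded on $X$.

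Fix $q\in X$ and put $m=(|\nabla\mu|+|\nabla^2\mu|)(q)$. The Killing equation gives $\nabla^3\mu=\Rm*\nabla\mu$, so $|\nabla^3\mu|\le Cm$ on the unit ball about $q$. Taylor's formula along geodesics of length $\delta\le1$ gives $\delta^2m\le C\sup|\mu|+C\delta^3m$. Choosing $\delta$ small, we find
\begin{equation}\label{eq:killing}
|\nabla\mu|+|\nabla^2\mu|\le C\quad\text{on }X .
\end{equation}
In particular $u_{xx}$, $u_{xs}$ and $u_{ss}$ are bounded.

(a) Differentiating \eqref{eq:cma} along $\xi$ gives $\Delta\mu=\xi f-\mu$. By \eqref{eq:killing}, the functions
\[
\xi_0f=\alpha u_{xs}+\beta u_{xt},\qquad \xi_1f=\alpha u_{ss}+\beta u_{st}
\]
are bounded. Hence so are $u_{xt}$ and $u_{st}$. Differentiating along $\alpha\xi_1+\beta\xi_2$ instead gives $\Delta f=|\nabla f|^2-f$. The trace of \eqref{eq:shrinker} shows that $\Delta f$ is bounded. So $\beta^2u_{tt}=\beta y+O(1)$.

(b) On the slice, $u_{xxx}=\partial\bar\partial\mu_0(\xi_0,\bar\xi_0)$, so $|u_{xxx}|\le Cu_{xx}$. For $x\ge1$ this gives
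\[
p\ge\int_{x-1}^xu_{xx}\ge c\,u_{xx}.
\]
By the description of the metric before \eqref{eq:det}, the unit elements of $\mathfrak{so}(6)$ act at a point of the slice by vectors of squared length at most $C(u_{xx}+p\coth x)$. So for $x\ge1$ the $\SO(6)$-orbit has diameter at most $C\sqrt p$. But $\SO(6)$ has no fixed point on $Q$, and hence none on $X$. By Theorem~\ref{thm:fixed}, the diameters of its orbits have a positive lower bound.

(c) Suppose not. Then there are points $q_j$ of the slice with $(p,a)\in K$, and a unit vector $\eta\in\R^2$, such that $|\eta_0\xi_0+\eta_1\xi_1|(q_j)\to0$. Let $H$ be the closure in $\SO(2)\times\mathrm U(1)$ of the one-parameter group generated by $\eta$.

A Killing field has constant length along its own flow. Given $\varepsilon>0$, some bounded segment of our one-parameter group is $\varepsilon$-dense in $H$. Together with \eqref{eq:killing}, this shows that the diameter of $H\cdot q_j$ tends to zero. By Theorem~\ref{thm:fixed}, $H$ has fixed points $q_j'$ with $d(q_j,q_j')\to0$.

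By \eqref{eq:killing}, for large $j$ we have $\mu_0(q_j')>0$, and the pair $(|p|,a)$ at $q_j'$ lies in the interior of $P_F^+$. The latter implies that $z\in Q^\circ$ and $\zeta\in\C^*$ at $q_j'$. As $H$ fixes $\zeta$, we get $\eta_1=0$. So the rotation of the $(z_1,z_2)$-plane fixes $z$. Then $\mu_0(q_j')=0$, because $\mu_0$ is the derivative of $U$ along the corresponding holomorphic field. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}}]
Suppose that the shrinker of Proposition~\ref{prop:exist} has bounded curvature. For $y>-1$ consider the partial Legendre transform
\[
\psi(x,s;y)=\inf_t\bigl(u(x,s,t)-yt\bigr).
\]
The infimum is attained at the unique $t=t(x,s;y)$ with $u_t=y$. Since $y$ is proper and equals $-1$ on $\{w=0\}$, the function $t$ is bounded when $y$ stays in a compact subset of $(-1,\infty)$. Thus $\psi=h+O(1)$ for each $y$. Writing $D^2\psi$ for the Hessian in $(x,s)$, we have
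\[
(\psi_x,\psi_s,\psi_y)=(p,a,-t),\qquad \det D^2u=u_{tt}\det D^2\psi,
\]
\begin{equation}\label{eq:schur}
\psi_{jl}=u_{jl}-\frac{u_{jt}u_{lt}}{u_{tt}}\qquad(j,l\in\{x,s\}).
\end{equation}
Let $\varphi(p,a;y)$ be the Legendre transform of $\psi(\,\cdot\,;y)$, which is defined on $P_F$ and has $\varphi_y=t$. We consider the Ding functional of the fibre,
\[
D(y)=\int\varphi\,d\pi_F-\log\int_{x>0}e^{-\psi}\sinh^4x\,dx\,ds .
\]
Since $\int a\,d\pi_F=0$, it is unchanged if we add an affine function of $a$ to $\varphi$.

\smallskip\noindent\emph{Step 1: $D(y)$ is bounded below as $y\to\infty$.}
Let $K$ be the convex hull of the point $(c_0/2,0)$ and the closed disc of radius $\frac12$ about $(4,0)$. It lies in the interior of $P_F^+$. By \eqref{eq:schur} and Lemma~\ref{lem:bdd}(a),(c), we have $D^2\varphi=(D^2\psi)^{-1}\le C$ on $K$ for all large $y$. By Lemma~\ref{lem:bdd}(b), $0<\varphi_p<1$ at $(c_0/2,0)$.

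Subtract an affine function of $a$ so that $\varphi$ and $\varphi_a$ vanish at that point. Then $|\varphi|+|\nabla\varphi|\le C$ on $K$. It follows that $\varphi\ge-C$ on $P_F$, and that
\[
\psi\ge4x+\tfrac12|(x,s)|-C .
\]
Hence $D(y)\ge-C$.

\smallskip\noindent\emph{Step 2: $D(y)\to-\infty$.}
For fixed $y$, define two probability densities on $\{x>0\}\subset\R^2$ by
\[
\rho\propto p^4e^{-\alpha_Fa}\det D^2\psi,\qquad \nu\propto e^{-\psi}\sinh^4x .
\]
The first is the pull-back of $\pi_F$ under $\nabla\psi$. Since $t$ is bounded, we may differentiate under the integrals to get
\begin{equation}\label{eq:Dprime}
D'(y)=\int t\,(\rho-\nu).
\end{equation}
The density $\nu$ decays exponentially, because $(4,0)$ is interior to $P_F$. Integrating by parts,
\[
\int a\,\nu=0,\qquad\int p\,\nu=4\int\nu\coth x>4 .
\]
By Lemma~\ref{lem:bar}(i), $\int a\,\rho=0$ and $\int p\,\rho=4-\kappa$ for some $\kappa>0$ independent of $y$. As $0\le p\le5$, it follows that $\|\rho-\nu\|_{L^1}\ge\kappa/5$.

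Now substitute $u=\psi+yt$ in \eqref{eq:rma}. By Lemma~\ref{lem:bdd}(a) and the definition of $G$, both $\log u_{tt}$ and $\log G$ are functions of $y$ alone, up to errors that tend to zero uniformly as $y\to\infty$. So
\[
yt=-\log(\rho/\nu)+(\alpha-\alpha_F)a+\gamma(y)+o(1)
\]
for some function $\gamma$. The second and third terms integrate to zero against $\rho-\nu$. By \eqref{eq:Dprime} and Pinsker's inequality,
\[
yD'(y)=-\int(\rho-\nu)\log\frac\rho\nu+o(1)\le-\|\rho-\nu\|_{L^1}^2+o(1)\le-\frac{\kappa^2}{25}+o(1).
\]
Therefore $D(y)\to-\infty$.

\smallskip
The two steps contradict each other, so $\sup_X|\Rm|=\infty$. The field $\nabla f$ belongs to the action of $(\C^*)^2$, so it is complete. Each metric of the flow $g(\tau)=-2\tau\,\Phi_\tau^*g$ is homothetic to $g$, and is therefore complete with unbounded curvature.
\end{proof}

\appendix
\section{Supporting results}

The compact solitons in Lemma~\ref{lem:compact} come from Delcroix's criterion, which relies on the theorem of Datar and Sz\'ekelyhidi \cite{DS16}. For the invariance statement see also \cite{TZ00}.

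\begin{thm}{\rm\cite[Theorem A]{Del20}}\label{thm:delcroix}
Let $M$ be a Fano manifold that is spherical under a connected reductive group, and let $\Delta^+$ be the moment polytope of $-K_M$. Let $\Phi$ be the set of positive roots not orthogonal to $\Delta^+$, let $2\rho$ be their sum, and let $\Xi$ be the cone generated by the spherical roots. Let $\ell$ be an affine function on $\Delta^+$ that is constant in the directions of $\Xi$. Suppose that the barycentre of $\Delta^+$ for the measure
\[
e^{-\ell(q)}\prod_{\gamma\in\Phi}\langle\gamma,q\rangle\,dq
\]
lies in the relative interior of $2\rho+\Xi$. Then $M$ carries a K\"ahler--Ricci soliton, invariant under a given maximal compact subgroup, whose potential $f$ is the moment function determined by $\ell$.
\end{thm}

We use two facts about log-concave functions.

\begin{thm}\label{thm:logconc}
\begin{enumerate}
\item[(i)] {\rm\cite{Pre73}} Integrating a log-concave function over some of its variables gives a log-concave function of the others.
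\item[(ii)] {\rm\cite{Bor73}} If $\vartheta$ is log-concave and integrable on $(0,\infty)$, then the sequence $\frac1{j!}\int_0^\infty r^j\vartheta\,dr$ is log-concave. In particular, a probability density $r^j\vartheta(r)$ with mean $m$ has variance at most $m^2/(j+1)$.
\end{enumerate}
\end{thm}

The regularity in \S\ref{sec:ex} uses the Chern--Lu inequality and a version of the Evans--Krylov theorem.

\begin{thm}\label{thm:reg}
\begin{enumerate}
\item[(i)] {\rm\cite{Lu68}} Let $\omega,\hat\omega$ be K\"ahler forms, with the curvature of $\hat\omega$ bounded, and put $S=\tr_\omega\hat\omega$. Then
\[
\Delta_\omega\log S\ge S^{-1}\langle\Ric(\omega),\hat\omega\rangle_\omega-CS,
\]
where $C$ depends only on that bound and the dimension.
\item[(ii)] {\rm\cite{Wan12}} Let $\phi$ be smooth and plurisubharmonic on the unit ball of $\C^n$. Suppose that $|\phi|$, its Euclidean Laplacian, and the $C^{1/2}$ norm of $\log\det(\phi_{j\bar k})$ are at most $C$. Then $\phi$ is bounded in $C^{2,\gamma}$ on the ball of radius $\frac12$, with $\gamma>0$ and the bound depending only on $n$ and $C$.
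\end{enumerate}
\end{thm}

A complete shrinker of bounded curvature has unit balls of volume bounded below \cite{CN09}, and hence positive injectivity radius \cite{CGT82}. Taking the centre of mass \cite{Kar77} of a small orbit gives the following.

\begin{thm}\label{thm:fixed}
For a complete shrinker of bounded curvature there is $\delta>0$ with the following property. If a compact group of isometries has an orbit of diameter $r<\delta$, then it fixes a point within distance $2r$ of that orbit.
\end{thm}

\end{document}
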